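\documentclass[reqno,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\D}{\mathcal D}
\newcommand{\W}{\mathcal W}
\newcommand{\Cyl}{\mathcal C}
\newcommand{\U}{\mathcal U}
\newcommand{\ee}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\pt}{\partial_t}
\newcommand{\na}{\nabla}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator*{\osc}{osc}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\title{Harmonic Ricci Flow on surfaces:\\ flow through singularities and long-time behaviour}
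\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Harmonic Ricci Flow on a closed oriented surface of any genus, with any closed target and any positive coupling constant, has a unique global solution through finitely many singularities. At a singularity, harmonic spheres split off and leave a cone point, whose angle deficit is the coupling constant times their energy. As $t\to\infty$, the flow decomposes the map into branched minimal immersions without loss of energy, and we determine the geometric limits of the domain. For large coupling, the curvature is bounded uniformly in time.
\end{abstract}

\section{Introduction and Results}
This article concerns the global behaviour of Harmonic Ricci Flow, the coupling of Ricci Flow and Harmonic Map Heat Flow introduced by M\"uller \cite{M12}, on two-dimensional domains. Taken separately, both flows are well understood on closed surfaces. The normalised Ricci Flow converges to a metric of constant curvature \cite{Ha,Chow}. The Harmonic Map Heat Flow can blow up \cite{CDY}, but Struwe \cite{St} showed that it continues through finitely many singular points, at which harmonic spheres split off. Our goal is a theorem of this kind for the coupled flow, together with a description of its limits.

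Let $M$ be a closed connected oriented surface of genus $\gamma\geq0$, let $N\subset\R^n$ be a closed Riemannian manifold, and fix a constant $\alpha>0$. For a metric $g$ with Gauss curvature $K$ and a map $\phi:M\to N$ with tension field $\tau$, put
\[
e=\tfrac12|d\phi|^2,\qquad E=\int_M e\,d\mu,\qquad P=d\phi\otimes d\phi-e\,g,\qquad S=2K-2\alpha e .
\]
The tensor $P$ vanishes exactly if $\phi$ is weakly conformal. For metrics of unit area, the volume preserving Harmonic Ricci Flow is
\begin{equation}\label{eq.N}
\left\{\begin{aligned}
\pt g&=(\bar S-S)g+2\alpha P,\\
\pt\phi&=\tau,
\end{aligned}\right.
\qquad\text{where }\ \bar S=\int_M S\,d\mu=4\pi\chi(M)-2\alpha E .
\end{equation}
The energy $E$ is non-increasing along it. We write $E_*\in(0,\infty]$ for the infimum of the energies of non-constant harmonic maps $S^2\to N$.

Buzano and Rupflin \cite{BR} proved that for $\gamma\geq1$ the flow is smooth for all time if $\alpha$ exceeds twice the maximal sectional curvature of $N$. They also allow $\alpha$ to depend on time, which we do not. They observed that some solutions must degenerate as $t\to\infty$, and left aside both the asymptotics and the case of the sphere. For general $\alpha$, Schiemanowski \cite{Sch} gave a blow-up criterion on surfaces, and Di Matteo \cite{DM} proved pseudolocality and analysed Type I singularities in all dimensions. For real-valued $\phi$, the long-time behaviour was studied by Lott and Sesum \cite{LS}. To our knowledge, the literature contains neither a continuation past a singular time nor a description of the asymptotics for general targets.

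The same objects describe the flow at singular times and at infinity. Let $C_\theta$ be the flat cone of total angle $\theta$, with vertex $o$ and radial function $r$.

\begin{defn}\label{def.cone}
A \emph{conical pair} $(X,g,\phi)$ consists of a complete Alexandrov surface $X$ without boundary, whose metric is a smooth Riemannian metric $g$ outside a finite set $Z$, and a smooth map $\phi:X\setminus Z\to N$ of finite energy. We require that $S$ is bounded below, and that at each $p\in Z$ the rescalings $(\rho^{-2}g,d\phi)$ converge as $\rho\to0$, smoothly away from the vertex, to $(C_{\theta_p},0)$ with $0<\theta_p<2\pi$.

A sequence of pointed smooth pairs \emph{converges with bubbling} to $(X,g,\phi)$ if it converges in the pointed Gromov--Hausdorff sense, smoothly on compact subsets of $X\setminus Z$, and
\begin{equation}\label{eq.angle}
e_i\,d\mu_i\rightharpoonup e\,d\mu+\sum_{p\in Z}m_p\,\delta_p,\qquad \theta_p=2\pi-\alpha m_p,
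\end{equation}
where each $m_p$ is a finite sum of energies of non-constant harmonic maps $S^2\to N$.

A smooth solution on $M'\times(T,T')$, with $M'$ closed and connected, \emph{emerges} from a compact conical pair $(X,g_T,\phi_T)$ if there is an embedding $\iota:X\setminus Z\to M'$ such that, as $t\searrow T$, the pairs $\iota^*(g(t),\phi(t))$ converge locally smoothly to $(g_T,\phi_T)$, $S$ stays bounded below, and $\limsup E(t)\leq E(g_T,\phi_T)$.
\end{defn}

Our first main result is the following.

\begin{thm}\label{thm.global}
Let $\gamma\geq 0$, $N$ and $\alpha>0$ be arbitrary.
\begin{enumerate}
\item[(i)] If a solution of \eqref{eq.N} is smooth on a maximal interval $[0,T)$ with $T<\infty$, then as $t\nearrow T$ it converges with bubbling to a conical pair which is homeomorphic to $M$ and has $Z\neq\emptyset$.
\item[(ii)] A solution emerges from this pair, and it is defined on a surface diffeomorphic to $M$. Any two such solutions differ by a fixed diffeomorphism, which is compatible with the embeddings $\iota$.
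\end{enumerate}
Consequently, every smooth initial pair of unit area generates a solution for all $t\geq0$, unique up to diffeomorphisms, which is smooth except at finitely many times, where it behaves as in (i) and (ii). The total number of cone points is at most $E(0)/E_*$.
\end{thm}

Singular times do occur, see Remark \ref{rem.example}. For the global solution we set
\[
E_\infty=\lim_{t\to\infty}E(t),\qquad \sigma=4\pi\chi(M)-2\alpha E_\infty .
\]
The next two theorems describe the asymptotics of the map and of the metric.

\begin{thm}\label{thm.map}
Let $t_i\to\infty$. After passing to a subsequence and changing $t_i$ by $o(1)$, there are a closed, possibly disconnected Riemann surface $\Sigma$, a finite set $Y\subset\Sigma$, and diffeomorphisms $f_i$ from $\Sigma\setminus Y$ onto the complement in $M$ of finitely many points and disjoint simple closed curves, with the following properties. The conformal structures of $f_i^*g(t_i)$ converge locally smoothly to that of $\Sigma$. The maps $\phi(t_i)\circ f_i$ converge in $C^0_{loc}\cap W^{1,2}_{loc}$ to a smooth map $\psi:\Sigma\to N$, which on each component is constant or a branched minimal immersion. Moreover
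\[
E_\infty=\Area(\psi).
\]
\end{thm}

We call a conical pair \emph{stationary} if $\phi$ is weakly conformal and harmonic and $K=\alpha e+\sigma/2$.

\begin{thm}\label{thm.metric}
Every sequence $t_i\to\infty$ has a subsequence along which $(M,g(t_i),\phi(t_i))$ behaves as follows.
\begin{enumerate}
\item[(a)] Let $\sigma<0$, as is always the case for $\gamma\geq2$. Then, based at finitely many mutually diverging sequences of points, it converges with bubbling to stationary conical pairs $X_1,\dots,X_k$ of total area $1$. Each has finitely many ends, and these are asymptotically hyperbolic cusps. If the cusps are truncated further and further out, the rest of $M$ consists of annuli whose energy tends to $0$ and discs whose energy tends to $2\pi/\alpha$.
\item[(b)] Let $\sigma=0$. Then either it converges with bubbling to a compact stationary conical pair, or the areas of all unit balls tend to zero uniformly.
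\item[(c)] Let $\sigma>0$, so that $M=S^2$. Then it converges with bubbling to a compact conical pair, which is either stationary or a gradient shrinking Ricci soliton with a constant map.
\end{enumerate}
\end{thm}

Collapse as in (b) happens for a flat torus mapped to a closed geodesic. We do not claim that the limits are independent of the subsequence.

\begin{cor}\label{cor.bounded}
If $\alpha E_*>2\pi$, then $K$, $d\phi$ and all their derivatives are bounded on $M\times[0,\infty)$. All limits in Theorem \ref{thm.metric} are then smooth and stationary, and no discs occur in (a).
\end{cor}

By the Gauss equation and Gauss--Bonnet, the hypothesis of \cite{BR} implies $\alpha E_*>8\pi$. In that regime and for $\gamma\geq2$, the only possible degeneration is thus the formation of pairs of cusps, with bounded curvature and with no loss of area or energy.

Theorems \ref{thm.global} and \ref{thm.map} have counterparts for Teichm\"uller Harmonic Map Flow \cite{RT,RTZ,HRT}, where the domain has constant curvature by construction. In our case the curvature may blow up, but the domain never changes its topology in finite time. For static solutions, the relation between energy and angle in \eqref{eq.angle} is familiar from cosmic strings \cite{CG}.

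We now outline the proofs. In contrast to \cite{BR}, we do not split the flow into conformal and horizontal parts. We use instead that $S$, and hence $K$, stays bounded below. In Section \ref{sec.reg} we combine this with Di Matteo's pseudolocality theorem to show that almost Euclidean area on one time slice gives regularity both forward and backward in time. Backward pseudolocality for Ricci Flow, under a scalar curvature bound, is due to Bamler and Zhang \cite{BZ}. Section \ref{sec.min} contains an energy identity for almost minimal maps which only needs an $L^1$-bound on $K$. In Section \ref{sec.cone} an area comparison shows that $S$ does not concentrate at cone points, which leads to \eqref{eq.angle}. In Section \ref{sec.out} we restart the flow. Uniqueness is delicate there, because the curvature is of size $A/t$ with $A$ large. We overcome this with an $L^p$-estimate for $p$ close to $1$, in which the curvature term almost cancels against the evolution of the area form. The main results are deduced in Section \ref{sec.long}.

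\section{Regularity from a single time slice}\label{sec.reg}
\subsection{Evolution equations and known results}
By a \emph{flow} we mean a smooth solution, on a closed connected surface, of the unnormalised system
\begin{equation}\label{eq.U}
\pt g=-Sg+2\alpha P,\qquad \pt\phi=\tau .
\end{equation}
Dividing $g$ by its area $V$ and using the time $\int V^{-1}dt$ gives \eqref{eq.N}. Since $V'=2\alpha E-4\pi\chi$ is bounded, a finite time interval for \eqref{eq.N} corresponds to a finite interval on which $V$ stays between positive constants.

All constants may depend on $N$ and $\alpha$. We write $d_t$, $B_t$, $|\cdot|_t$ and $E_t(\cdot)$ for distances, balls, areas and energies of subsets at time $t$. We fix a non-increasing smooth function $\xi$ with $\xi=1$ on $[0,\frac12]$, $\xi=0$ on $[1,\infty)$ and $\xi'^2\leq C\xi$.

With $\D=|\tau|^2+\alpha|P|^2$, the evolution equations of \cite{M12} become
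\begin{gather}
\pt d\mu=-S\,d\mu,\qquad \pt(e\,d\mu)=\big(\Div\langle\tau,d\phi\rangle-\D\big)d\mu,\label{eq.mu}\\
(\pt-\Delta)S=S^2+2\alpha\D,\qquad (\pt-\Delta)e\leq-|\na d\phi|^2+Ce^2.\label{eq.S}
\end{gather}
Both $E$ and $\iint\D\,d\mu\,dt$ are invariant under parabolic rescaling. The condition $S\geq-1$ is preserved. It says that $K\geq\alpha e-\frac12$, so an upper bound on $K$ controls $|K|+e$. It also gives $|U|_t\leq\ee^{t-s}|U|_s$ for $s\leq t$ and every set $U$. We use the following known facts.

\begin{enumerate}
\item[(F1)] \emph{Derivative estimates} (\cite[Section 6]{M12}, \cite[Section 2]{DM}). A bound on $|K|+e$ in a parabolic cylinder bounds all derivatives of $K$ and $\phi$ in the interior. As for Ricci Flow, the same Bernstein argument gives bounds up to the initial time if the initial data have bounded derivatives. Hamilton's compactness theorem holds, and a flow extends as long as $|K|$ is bounded.

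\item[(F2)] \emph{Distance distortion} (\cite[Lemma 8.3]{Pe}, \cite[Section 2.1]{DM}). If $K\leq\rho^{-2}$ on $B_t(x,\rho)$, then $(\pt-\Delta)d_t(x,\cdot)\geq-C/\rho$ outside this ball in the barrier sense. If also $K\leq\rho^{-2}$ on $B_t(y,\rho)$, then $\pt d_t(x,y)\geq-C/\rho$.

\item[(F3)] \emph{Pseudolocality.} Call $x$ \emph{$(\delta,r)$-flat} if $|B(x,r)|\geq(1-\delta)\pi r^2$. There is $\delta_0>0$ such that if $S\geq-1$, $r\leq\delta_0$ and $x$ is $(\delta_0,r)$-flat at time $s$, then
\[
|K|\leq\frac{2}{t-s}\quad\text{on }B_t(x,\sqrt{t-s})
\]
at all times $t\in(s,s+\delta_0r^2]$ at which the flow exists. Indeed, by \cite[Theorem 1.1]{CM} an almost Euclidean isoperimetric inequality holds on a ball $B_s(x,cr)$. Under this condition on $B_s(x,r_0)$ and $S\geq-r_0^{-2}$, \cite[Theorem 1.5]{DM} gives $|K|\leq(t-s)^{-1}+(\eps r_0)^{-2}$ on $B_t(x,\eps r_0)$ for $t-s\leq(\eps r_0)^2$, with $\eps=\eps(N,\alpha)$. Take $\eps r_0=\sqrt{t-s}$.

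\item[(F4)] \emph{Alexandrov limits} (\cite{BGP,Ka}). Pointed closed surfaces with $K\geq-1$ and $|B(x_i,1)|\geq\kappa>0$ subconverge, with their area measures, to an Alexandrov surface $X$ without boundary. If $X$ is compact, it is homeomorphic to the approximating surfaces. Each tangent cone of $X$ is a cone $C_\theta$ with $0<\theta\leq2\pi$, and for every $\delta>0$ the set of points with $\theta\leq2\pi-\delta$ is locally finite.
\end{enumerate}

We also need an elementary comparison result.

\begin{lemma}\label{lem.disc}
Let $(M_i,g_i)$ be closed surfaces with $K\geq-o(1)$, containing embedded annuli on which $g_i$ converges smoothly to $\{R/2\leq r\leq4R\}\subset C_\theta$, where $\theta>0$. For large $i$, the circle $\{r=R\}$ bounds a disc $D_i$ on its inner side. Every point of $D_i$ lies within $R+o(1)$ of $\partial D_i$, and
\[
|D_i|\leq\tfrac12\theta R^2+o(1),\qquad \int_{D_i}K\,d\mu\to2\pi-\theta .
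\]
\end{lemma}
\begin{proof}
The circle has length $\theta R+o(1)$ and geodesic curvature $1/R+o(1)$. Cut $M_i$ along it, and let $D_i$ be the component containing the inner side. By Jacobi field comparison, the inward normal geodesics stop minimising after length $R+o(1)$, and until then they sweep out area at most $\frac12\theta R^2+o(1)$. So $D_i$ cannot contain the outer side, which would be at distance at least $3R-o(1)$. Finally, Gauss--Bonnet gives $2\pi\chi(D_i)=\int_{D_i}K\,d\mu+\theta+o(1)>0$.
\end{proof}

\subsection{Distances and $\eps$-regularity}
The next lemma requires no upper curvature bound.

\begin{lemma}\label{lem.dist}
For every $\kappa>0$ there is $C=C(\kappa)$ with the following property. Consider a flow with $S\geq-1$ and times with $0<t-s\leq1/C$. If the unit balls about $y_1$ and $y_2$ have area at least $\kappa$ at both times, then
\[
d_t(y_1,y_2)\geq d_s(y_1,y_2)-C\sqrt{t-s}.
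\]
\end{lemma}
\begin{proof}
We claim that there is $c=c(\kappa)>0$ such that, on a closed surface with $K\geq-1$ and $|B(y,1)|\geq\kappa$, for every $R\leq1$ there is $\rho\in(0,R]$ for which all points at distance $\rho$ from $y$ are $(\delta_0,cR)$-flat. Otherwise, take counterexamples with $c_i\to0$, rescale them to $R=1$ and pass to a limit by (F4). Its tangent cone at $y$ is flat away from the vertex. Hence for small $\rho$ and some $r\ll\rho$, all points at distance $\rho$ from $y$ are $(\delta_0/2,r)$-flat. By convergence of areas and Bishop--Gromov, for large $i$ all points at distance $\rho$ from $y_i$ are $(\delta_0,r')$-flat for every $r'\leq r$. This contradiction proves the claim.

Apply it at time $s$ to $y_j$, with $R$ defined by $\delta_0(cR)^2=t-s$, and let $U=B_s(y_j,\rho)$. Then $|U|_t\leq CR^2$, while Bishop--Gromov gives $|B_t(y_j,LR)|_t\geq\frac12\kappa L^2R^2$ if $LR\leq1$. For a large $L=L(\kappa)$, the connected set $B_t(y_j,LR)$ is therefore not contained in $U$, and so it contains a point $z_j\in\partial U$. This point lies within $C\sqrt{t-s}$ of $y_j$ at both times, and it is $(\delta_0,cR)$-flat at time $s$. By (F3) and (F2), $\partial_{t'}d_{t'}(z_1,z_2)\geq-C(t'-s)^{-1/2}$ for $s<t'\leq t$. Integrating gives the result.
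\end{proof}

\begin{prop}\label{prop.reg}
There is $\delta_1>0$ with the following property. Consider a flow with $S\geq-1$ which exists at least on $[t-r^2,t]$, where $r\leq\delta_1$. If $x$ is $(\delta_1,r)$-flat at time $t$, then $|K|+e\leq(\delta_1r)^{-2}$ on $B_t(x,\delta_1r)$, at all times $t'$ with $|t'-t|\leq(\delta_1r)^2$ at which the flow exists.
\end{prop}
\begin{proof}
If $\delta_1$ is small, then by Bishop--Gromov every $y\in B_t(x,\delta_1r)$ is $(\delta_0/2,r)$-flat at time $t$. Fix such a point, rescale to $r=1$ and $t=0$, and let $B$ be the closure of $B_0(y,1)$.

Suppose that $B\subset B_s(y,2)$ for some $s\in[-1,0]$. As $|B|_s\geq\ee^{s}|B|_0$, the unit balls about all points of $B$ then have a universal lower area bound at the times $s$ and $0$. For $|s|\leq c$, Lemma \ref{lem.dist} improves the inclusion to $d_s(y,\cdot)\leq1+C\sqrt{|s|}\leq\frac32$ on $B$. By continuity, this holds for all $s\in[-c,0]$. Hence
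\[
\big|B_s\big(y,1+C\sqrt{|s|}\big)\big|_s\geq\ee^{s}(1-\delta_0/2)\pi .
\]
For a fixed small $s<0$, the point $y$ is thus $(\delta_0,\rho)$-flat at time $s$ for some $\rho\in[1,2]$. Now (F3) gives $|K|(y,t')\leq4/|s|$ for $|t'|\leq|s|/2$.
\end{proof}

\subsection{Non-collapsing}
For $\lambda>0$ and $\int u^2d\mu=1$, the entropy of \cite{Pe,M12} is
\[
\W(g,\phi,u,\lambda)=\int\big(\lambda(4|\na u|^2+Su^2)-u^2\log u^2\big)d\mu-\log(4\pi\lambda)-2 .
\]
Let $W(g,\phi,\lambda)$ be its infimum over $u$. If $\lambda=T-t$ and $u^2=(4\pi\lambda)^{-1}\ee^{-f}$ solves $-\pt u^2=\Delta u^2-Su^2$ along a flow, then by \cite[Section 7]{M12}
\begin{equation}\label{eq.W}
\frac{d\W}{dt}=2\lambda\int\Big(\big|\tfrac12(S-\lambda^{-1})g-\alpha P+\na^2f\big|^2+\alpha|\tau-d\phi(\na f)|^2\Big)u^2d\mu .
\end{equation}
In particular $W(g(t),\phi(t),T-t)$ is non-decreasing. The second part of the next lemma adapts Topping's diameter estimate \cite{T05}.

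\begin{lemma}\label{lem.nc}
Let $(g,\phi)$ be a smooth pair on a closed surface, with $S\geq-\Lambda$ and area in $[\Lambda^{-1},\Lambda]$.
\begin{enumerate}
\item[(i)] If $\diam\leq\Lambda$, then $\W(g,\phi,u,\lambda)\geq\lambda\int|\na u|^2d\mu-C(\Lambda)$ for all $\lambda\leq\Lambda$.
\item[(ii)] If $W(g,\phi,\lambda)\geq-\Lambda$ for all $\lambda\leq1$, then $\diam\leq C(\Lambda)$ and all unit balls have area at least $1/C(\Lambda)$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (i), the bounds on $K$, diameter and area give the Sobolev inequality $\int u^4\leq C(1+\int|\na u|^2)$. The claim follows, since $\int u^2\log u^2\leq\log\int u^4$.

For (ii), test $\W$ with $\lambda=r^2\leq1$ and a multiple of $\xi(d(x,\cdot)/r)$. By volume doubling,
\[
-\Lambda\leq C+\frac{Cr^2}{|B(x,r)|}\int_{B(x,r)}S_+\,d\mu+\log\frac{|B(x,r)|}{r^2}.
\]
Let $\kappa=\ee^{-\Lambda-C-1}$. If $|B(x,1)|<\kappa$, then $|B(x,r)|=\kappa r^2$ for some $r<1$, and therefore $\int_{B(x,r)}S_+\geq\kappa/C$. So $1+S_+$ has a definite integral over every unit ball. Its total integral is bounded, because $\int S\leq8\pi$ and $S\geq-\Lambda$. This bounds the number of disjoint unit balls, and hence the diameter. The area bound follows from Bishop--Gromov.
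\end{proof}

Since $W(g(t),\phi(t),\lambda)\geq W(g(0),\phi(0),t+\lambda)$, a flow has bounded diameter and is uniformly non-collapsed on any bounded time interval on which its area stays between positive constants. The bounds depend on the initial data only through the diameter and the lower bound on $S$.

\section{Almost minimal maps on degenerating surfaces}\label{sec.min}
This section does not use the flow. The idea of resolving concentration by marked points is Gromov's, see \cite{Hum}. The neck estimate follows Ding and Tian \cite{DT}, with the Hopf differential used as in \cite{HRT}.

\begin{prop}\label{prop.min}
Let $(g_i,\phi_i)$ be smooth pairs on $M$ with $\int(1+|K|+e)d\mu\leq\Lambda$ and $\eta_i^2:=\int\D\,d\mu\to0$. Then the following holds along a subsequence.
\begin{enumerate}
\item[(i)] There are $\Sigma$, $Y$, $f_i$, $\psi$ as in Theorem \ref{thm.map}, and $E(g_i,\phi_i)\to\Area(\psi)$. If $M=S^2$, all components of $\Sigma$ are spheres.
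\item[(ii)] Suppose also that $\int|S-\sigma|d\mu\to0$ for a constant $\sigma<0$. Then for every $\beta>0$ there is $L$ such that, for large $i$, $(M,g_i)$ is covered up to area $\beta$ by $L$ balls of radius $L$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\nu_i=(1+|K|+e)d\mu$, let $\DD_r\subset\C$ be the disc of radius $r$ with $\DD=\DD_1$, and let $\eps=\eps(N,\gamma)>0$ be small.

\smallskip
\textbf{Marked points.} By Riemann--Roch, $(M,g_i)$ carries a non-constant meromorphic function $\Pi$ of degree $d\leq\gamma+1$. Choose a bounded number of vertical lines, at least two, which divide $\C$ into strips and half-planes of $\Pi_*\nu_i$-measure at most $\eps$. Do the same with horizontal lines, and let $G$ be the set of intersection points. A square with sides parallel to the axes which misses $G$ then has measure at most $\eps$. Put $Y_i=\Pi^{-1}(G\cup\{\infty\})$. We claim that there is $c=c(\gamma)>0$, independent of $\eps$, with
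\begin{equation}\label{eq.small}
\nu_i(f(\DD_c))\leq\eps\quad\text{for all injective holomorphic }f:\DD\to M\setminus Y_i .
\end{equation}
To see this, let $h=\Pi\circ f$ and let $a\in G$ be closest to $h(0)$. The function $h-a$ has no zeros and takes each value at most $d$ times. So the image of $\log(h-a)$ contains no disc of radius larger than $\pi d$, and Bloch's theorem bounds its derivative on $\DD_{1/2}$ by $Cd$. Hence $|h-h(0)|\leq\frac12|h(0)-a|$ on $\DD_c$, and $h(\DD_c)$ lies in a square which misses $G$.

\smallskip
\textbf{Local estimates.} Consider a conformal disc $\DD$ with $\nu_i(\DD)\leq\eps$, and write $g_i=\ee^{2u}|dz|^2$. Split $u=u_1+u_2$, where $-\Delta u_1=K\ee^{2u}$, $u_1|_{\partial\DD}=0$, and $u_2$ is harmonic. The Brezis--Merle inequality \cite{BM} gives $\int_\DD\ee^{6|u_1|}\leq C$. As $\ee^{u_2}$ is subharmonic, $\sup_{\DD_{1/2}}\ee^{u_2}\leq C\|\ee^u\|_{L^2}\|\ee^{-u_1}\|_{L^2}$. Therefore
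\[
\|\ee^u\|_{L^6(\DD_{1/2})}\leq C|\DD|_{g_i}^{1/2}.
\]
By Morrey's inequality, $\DD_{1/2}$ has bounded $g_i$-diameter. By H\"older's inequality, the Euclidean tension field $\ee^{2u}\tau$ has norm at most $C\eta_i|\DD|^{1/2}_{g_i}$ in $L^{3/2}(\DD_{1/2})$. The small energy estimate of \cite{SU,DT} now gives
\begin{equation}\label{eq.SU}
\|d\phi_i\|_{W^{1,3/2}(\DD_{1/4})}\leq C\big(E(\DD)^{1/2}+\eta_i|\DD|_{g_i}^{1/2}\big).
\end{equation}

\smallskip
\textbf{The limit.} Apply Deligne--Mumford compactness \cite{Hum} to the complete hyperbolic metrics on $M\setminus Y_i$ conformal to $g_i$. This gives $\Sigma\setminus Y$ and the maps $f_i$, and the components have genus zero if $M$ has. The image of a compact subset of $\Sigma\setminus Y$ is covered by boundedly many discs on which \eqref{eq.SU} holds. So $\phi_i\circ f_i$ subconverges in $C^0_{loc}\cap W^{1,2}_{loc}$ to a harmonic map $\psi$, which extends over $Y$ by \cite{SU}. It is weakly conformal, because the conformally invariant norm $\|P\|_{L^1}$ tends to zero.

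\smallskip
\textbf{The necks.} It remains to consider the degenerating collars and the cusps of $M\setminus Y_i$. These are conformal to cylinders $\Cyl=[-l_i,l_i]\times S^1$ with $l_i\to\infty$, or $\Cyl=[0,\infty)\times S^1$, with coordinates $(s,\vartheta)$. Let $\Cyl_R$ be $\Cyl$ shortened by $R$ at each finite end, and let $\U_s=[s-1,s+1]\times S^1$. For $s$ at distance at least $2$ from the ends and $i$ large, \eqref{eq.small} and \eqref{eq.SU} give
\begin{equation}\label{eq.osc}
\Big(\osc_{[s-\frac12,s+\frac12]\times S^1}\phi_i\Big)^2+\int_{\{s\}\times S^1}\big(|\partial_s\phi_i|^2+|\partial_\vartheta\phi_i|^2\big)d\vartheta\leq C\big(E(\U_s)+\eta_i^2|\U_s|\big)\leq C\eps .
\end{equation}
Here areas refer to $g_i$, and $C$ does not depend on $\eps$. Let $\bar\phi_i(s)$ be the mean of $\phi_i$ over $\{s\}\times S^1$. In the flat metric we have $|\Delta\phi_i|\leq C|\na\phi_i|^2+\ee^{2u}|\tau|$. Multiplying $\Delta\phi_i$ by $\phi_i-\bar\phi_i$ and integrating over $\Omega=[a,b]\times S^1$ yields
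\[
\int_\Omega|\partial_\vartheta\phi_i|^2\leq C\sqrt\eps\,\big(E(\Omega)+\eta_i|\Omega|^{1/2}\big)+C\sum_{s\in\{a,b\}}\big(E(\U_s)+\eta_i^2|\U_s|\big).
\]
Moreover $\int_\Omega\big||\partial_s\phi_i|^2-|\partial_\vartheta\phi_i|^2\big|\leq C\|P\|_{L^1(\Omega)}\leq C\eta_i|\Omega|^{1/2}$. For small $\eps$ we can absorb the first term and obtain
\begin{equation}\label{eq.neck}
E(\Omega)\leq C\big(E(\U_a)+E(\U_b)+\eta_i|\Omega\cup\U_a\cup\U_b|^{1/2}\big).
\end{equation}
In a cusp we let $b\to\infty$, so that $E(\U_b)\to0$. The end pieces of $\Cyl_R$ converge to annuli in $\Sigma$, which shrink to points of $Y$ as $R\to\infty$. Hence $\lim_{R\to\infty}\limsup_iE(\Cyl_R)=0$, which proves (i).

\smallskip
\textbf{The area.} Topping's isoperimetric inequality \cite{T99} says that $4\pi\chi\,|\Omega|\leq\ell^2+2\int_0^{|\Omega|}(|\Omega|-x)K^*(x)dx$ for a domain $\Omega$ with Euler characteristic $\chi$ and boundary length $\ell$, where $K^*$ is the decreasing rearrangement of $K$. Since $K\leq\frac\sigma2+\alpha e+\frac12|S-\sigma|$, for an annulus it gives
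\[
\tfrac12|\sigma|\,|\Omega|^2\leq\ell^2+|\Omega|\Big(2\alpha E(\Omega)+\int_M|S-\sigma|d\mu\Big).
\]
By Cauchy--Schwarz, each component of $\Cyl_R\setminus\Cyl_{2R}$ contains a circle of $g_i$-length at most $CR^{-1/2}$. In a cusp there are also arbitrarily short circles near the puncture. Taking $\Omega$ between such circles, we find $\lim_{R\to\infty}\limsup_i|\Cyl_{2R}|=0$. The complement of the cylinders $\Cyl_{2R}$ is covered by $C(R)$ discs of bounded $g_i$-diameter. This proves (ii).
\end{proof}

\section{Formation of cone points}\label{sec.cone}
Gauss--Bonnet equates the angle deficit of a cone point with the concentrated mass of $K=\alpha e+S/2$. The following argument shows that $S$ contributes nothing.

\begin{lemma}\label{lem.cone}
Let $(g_i,\phi_i)$ be flows on $M\times[-T_i,0]$ with $T_i\to\infty$, $S\geq-o(1)$ and $\iint\D\to0$. Suppose that $(M,g_i(0),x_i)$ converges to $(C_\theta,o)$ in the pointed Gromov--Hausdorff sense, where $0<\theta<2\pi$. Then $E_0(B_0(x_i,1))\to(2\pi-\theta)/\alpha$, and this number is a finite sum of energies of harmonic spheres.
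\end{lemma}
\begin{proof}
We may pass to subsequences. A point of $C_\theta$ at radius $r$ is the centre of a Euclidean ball of radius comparable to $r$. By Proposition \ref{prop.reg}, suitably rescaled, and (F1), the flows converge smoothly on a region $\{r>0,\ -cr^2<t\leq0\}$. The limit has $S\geq0$. At $t=0$ it has $K=0$, hence $e=S=0$. The strong maximum principle for \eqref{eq.S} gives $S\equiv0$ and $\D\equiv0$. On the whole region, the limit is therefore the static cone with a constant map.

Fix $R>1$ with $cR^2>4$, and let $D_i\ni x_i$ be the time-independent domain bounded by the circle $\{r=R\}$. Lemma \ref{lem.disc} applies to it uniformly for $t\in[-1,0]$. In particular $|D_i|_{-1}\leq\frac12\theta R^2+o(1)$, whereas $|D_i|_0\to\frac12\theta R^2$ by (F4). Thus
\[
\int_{-1}^0\int_{D_i}S\,d\mu\,dt=|D_i|_{-1}-|D_i|_0\leq o(1).
\]
As $S\geq-o(1)$, there are times $s_i\in[-1,0]$ at which $\int_{D_i}(|S|+\D)d\mu\to0$. By Lemma \ref{lem.disc},
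\[
\alpha E_{s_i}(D_i)=\int_{D_i}(K-S/2)\,d\mu\to2\pi-\theta .
\]
By \eqref{eq.mu} we have $E_0(D_i)-E_{s_i}(D_i)\to0$, because both $\iint\D$ and the flux through $\partial D_i$ tend to zero. The energy of $D_i\setminus B_0(x_i,1)$ at time $0$ also tends to zero. This proves the first claim.

Near $\partial D_i$, the pairs at time $s_i$ converge smoothly to a flat annulus and a constant map. By attaching a cap, we can extend them from $D_i$ to pairs on $S^2$ which converge smoothly outside $D_i$, with a constant limit map. Proposition \ref{prop.min}(i) applies to these pairs and gives the second claim.
\end{proof}

\begin{prop}\label{prop.comp}
Let $(g_i,\phi_i)$ be flows on $M\times[-s_0,0]$, $s_0>0$, with $S\geq-C$, $E\leq C$, $|B_0(x_i,1)|_0\geq\kappa>0$ and
\[
\lim_{s\searrow0}\limsup_{i\to\infty}\int_{-s}^0\int_M\D\,d\mu\,dt=0 .
\]
Then a subsequence of $(M,g_i(0),\phi_i(0),x_i)$ converges with bubbling to a conical pair. Near each point of $X\setminus Z$, the flows converge smoothly on a short time interval.
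\end{prop}
\begin{proof}
Take a limit $X$ by (F4), and let $Z$ be the locally finite set of points with $\theta\leq2\pi(1-\delta_1)$. Near any other point, Proposition \ref{prop.reg} applies at a fixed scale for large $i$. By (F1) we get smooth convergence there, along a subsequence.

Let $p\in Z$. Points at a small distance $r$ from $p$ are $(\delta_1/2,cr)$-flat. So Proposition \ref{prop.reg} and (F1) give scale invariant bounds on all derivatives near $p$, and the rescalings at $p$ converge smoothly to $C_{\theta_p}\setminus\{o\}$. Since $S$ is bounded below, the rescaled differentials $d\phi$ tend to zero.

The energy measures subconverge to $e\,d\mu+\sum m_p\delta_p$ with $m_p\geq0$. Choose $p_i\to p$, and let $r_i\to0$ so slowly that $(M,r_i^{-2}g_i(0),p_i)\to(C_{\theta_p},o)$ and $E_0(B_0(p_i,r_i))\to m_p$. Apply Lemma \ref{lem.cone} to the flows on $[-r_i,0]$, rescaled by $r_i^{-2}$. This gives \eqref{eq.angle}. In particular $m_p\geq E_*$, so $Z$ is finite.
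\end{proof}

\begin{prop}\label{prop.T}
Let $(g,\phi)$ be a flow on a maximal interval $[0,T)$, $T<\infty$, whose area does not tend to zero. As $t\nearrow T$, it converges with bubbling to a conical pair which is homeomorphic to $M$ and has $Z\neq\emptyset$.
\end{prop}
\begin{proof}
We may assume $S\geq-1$. By Lemma \ref{lem.nc}, the flow is uniformly non-collapsed and has bounded diameter. So Lemma \ref{lem.dist} gives $d_t\geq d_s-C\sqrt{T-s}$ for $s<t$ close to $T$. It follows that $d_T=\lim d_t$ exists pointwise and that $d_s\leq d_T+C\sqrt{T-s}$.

A finite set which is $\beta$-separated for $d_T$ is $\beta/2$-separated at times close to $T$, so its cardinality is bounded in terms of $\beta$. Hence $d_T$ admits a finite $\beta$-net. For $s$ close to $T$, every point is also within $d_s$-distance $2\beta$ of its net point. Pointwise convergence on the net now shows that $d_t\to d_T$ uniformly. Thus $(M,g(t))$ converges to $X=M/\{d_T=0\}$, which is homeomorphic to $M$ by (F4).

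Since $\iint\D\leq E(0)$, Proposition \ref{prop.comp} applies along every sequence $t_i\nearrow T$. If $x\in M$ projects to $X\setminus Z$, then for some fixed $r$ it is $(\delta_1,r)$-flat at all times close to $T$. By Proposition \ref{prop.reg} and (F1), $(g(t),\phi(t))$ converges smoothly near $x$. So the limit pair does not depend on the sequence, and by \eqref{eq.angle} neither do the $m_p$. If $Z$ were empty, the flow would extend past $T$.
\end{proof}

\section{Flowing out of cone points}\label{sec.out}
Throughout this section, $(X,g_0,\phi_0)$ is a compact conical pair with $Z\neq\emptyset$, and $r=d(\cdot,Z)$. We consider flows which emerge from it at time $0$. For Ricci Flow alone, smoothing under a lower curvature bound was carried out by Simon \cite{Si}, and uniqueness on Alexandrov surfaces was proved by Richard \cite{Ri}.

\subsection{A priori estimates}
\begin{lemma}\label{lem.smooth}
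For every $\Lambda$ there are $\eps,\kappa,A>0$, and for every $\rho>0$ there is $\delta=\delta(\Lambda,\rho)>0$, with the following property. Suppose that a smooth pair on a closed surface has $S\geq-1$, diameter at most $\Lambda$, area at least $1/\Lambda$, and energy at most $\eps$ on all balls of radius $\rho$. Then its flow exists on $[0,\delta]$, with $K\leq A/t$ and $|B_t(x,1)|_t\geq\kappa$ for all $x$.
\end{lemma}
\begin{proof}
The initial area and energy are bounded in terms of $\Lambda$, and $-8\pi\leq V'\leq V$. So Lemma \ref{lem.nc} provides $\kappa$ for a definite time, as long as the flow exists.

While $K\leq A/t$, the function $\eta=\xi\big((d_t(x,\cdot)+C\sqrt{At})/\rho\big)$ is non-increasing in $t$ by (F2). Then \eqref{eq.mu} gives
\[
\frac{d}{dt}\int\eta^2e\,d\mu\leq\int|\na\eta|^2|d\phi|^2d\mu\leq C(\Lambda)\rho^{-2}.
\]
Hence there is $\delta=\delta(\Lambda,\rho,\eps,A)\leq\min(1,\rho^2)$ such that all balls of radius $\rho/4$ have energy at most $2\eps$, as long as $t\leq\delta$ and the curvature bound holds.

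If the lemma fails, there are $\eps_i\to0$, $A_i\to\infty$, and flows with a first time $t_i\leq\delta_i$ at which $K(x_i,t_i)=A_i/t_i$ for some $x_i$. Rescale by this factor. By (F1) we obtain in the limit a complete non-flat ancient solution with bounded non-negative curvature, Euclidean area growth and zero energy. This is a Ricci Flow, and it contradicts \cite[Proposition 11.4]{Pe}, by which such a flow has asymptotic volume ratio zero.
\end{proof}

The next estimate is modelled on one of Chen \cite{Chen}.

\begin{lemma}\label{lem.local}
Suppose that a flow on $[0,\delta]$, $\delta\leq1$, has $S\geq-1$ and $K\leq A/t$. If $\rho\leq1$ and $K(\cdot,0)\leq\rho^{-2}$ on $B_0(x,\rho)$, then $K\leq C(A)\rho^{-2}$ on $B_0(x,\rho/2)\times[0,\delta]$.
\end{lemma}
\begin{proof}
The function $Q=S+2+4\alpha e$ satisfies $2(K+1)\leq Q\leq4(K+1)$. By \eqref{eq.S} and $|\tau|^2\leq2|\na d\phi|^2$, we have $(\pt-\Delta)Q\leq CQ^2$. Let $L^2$ be the maximum of $(\rho-d_0(x,\cdot))^2Q$ over $B_0(x,\rho)\times[0,\delta]$, attained at $(y,t_0)$. We may assume that $L$ is large.

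Rescale the flow, and $Q$ like a curvature, so that $Q(y,t_0)=1$. Then $t_0\leq4(A+1)$. On $B_0(y,L/2)\times[0,t_0]$ we have $Q\leq4$, hence $(\pt-\Delta)Q\leq CQ$, and initially $Q\leq8L^{-2}$. The metrics are uniformly equivalent there, so $\eta=\xi(C(A)d_t(y,\cdot)/L)$ is supported in this set. By (F2), $(\pt-\Delta)\eta+2|\na\eta|^2/\eta\leq C(A)/L$. The maximum principle for $\eta Q$ gives $1\leq C(A)/L$.
\end{proof}

\subsection{Existence}
\begin{prop}\label{prop.ex}
There is a flow which emerges from $(X,g_0,\phi_0)$, on a surface homeomorphic to $X$.
\end{prop}
\begin{proof}
We round off each $p\in Z$ without losing the lower bound on $S$. Let $b=2\pi/\theta_p>1$. Choose a smooth function $F$ with $F=0$ on $[0,\infty)$, $F''<0$ on $(-\infty,0)$, and $F(s)=(b-1)s-\ee^{2bs}+\mathrm{const}$ near $-\infty$. The conformal coordinate $z$ of the cone has $|z|=r^b$. So $\hat g=\ee^{2F(\log r)}g_{C_{\theta_p}}$ is smooth across the vertex, and it has positive curvature on $\{r<1\}$.

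For small $\rho$, identify an annulus around $p$ with $\{\frac18\leq r\leq2\}\subset C_{\theta_p}$ in such a way that $g=\rho^{-2}g_0$ converges to the cone metric as $\rho\to0$. Let $s$ be the $g$-harmonic function on this annulus with boundary values $\log r$. Then $s\to\log r$ smoothly. Replace $g$ by $\ee^{2F(s)}g$. This changes nothing near $r=2$, and it turns $S$ into
\[
\ee^{-2F(s)}\big(S-2F''(s)|\na s|^2\big)\geq-C\rho^2 .
\]
On $\{\frac14\leq r\leq\frac12\}$, the new pair is arbitrarily close to $\hat g$ with a constant map, and for that pair $S>0$. We can therefore interpolate to that pair on this annulus while keeping $S>0$, and use it to fill in the disc.

Scaling back, we get smooth pairs on closed surfaces $X_\rho$. They have $S\geq-C$, and agree with $(g_0,\phi_0)$ outside discs whose diameter and energy tend to zero. After one fixed rescaling, Lemma \ref{lem.smooth} applies to them with constants independent of $\rho$. By (F1) and (F4), their flows subconverge up to diffeomorphisms to a flow on $M'\times(0,\delta]$, with $M'$ homeomorphic to $X$, $S\geq-C$ and $E\leq E(g_0,\phi_0)$.

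By Lemma \ref{lem.local} and (F1), the flows also subconverge smoothly on compact subsets of $(X\setminus Z)\times[0,\delta]$. The inclusions into $X_\rho$, composed with the above diffeomorphisms, then subconverge to a local isometry $\iota:X\setminus Z\to M'$ between the two limits. It is injective, being a local diffeomorphism and a smooth limit of embeddings.
\end{proof}

\subsection{Uniqueness}
\begin{prop}\label{prop.uniq}
Let $(M_a,g_a,\phi_a)$, $a=1,2$, be flows emerging from $(X,g_0,\phi_0)$, with embeddings $\iota_a$. Then their areas tend to $|X|$ as $t\to0$, and there is a diffeomorphism $\Psi:M_2\to M_1$ with $\Psi^*(g_1,\phi_1)=(g_2,\phi_2)$ and $\Psi\circ\iota_2=\iota_1$.
\end{prop}
\begin{proof}
We may assume $S\geq-1$, and we regard $X\setminus Z$ as a subset of both $M_1$ and $M_2$.

\smallskip
\textbf{Bounds for both flows.} Let $\rho$ be small, and $t$ small depending on $\rho$. By Lemma \ref{lem.disc}, the circle of radius $\rho$ in the conical annulus around $p\in Z$ bounds a disc $D_\rho\subset M_a$, of diameter at most $C\rho$ and area at most $C\rho^2$ at time $t$. These discs and $X\setminus Z$ cover $M_a$. So the diameters of $M_a$ stay bounded and the areas tend to $|X|$. As $S\geq-1$, the bound $|D_\rho|_t\leq C\rho^2$ persists for $t\leq1$.

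Since $\limsup E(t)\leq E(g_0,\phi_0)$, the energy of small balls is uniformly small as $t\to0$. Applying Lemma \ref{lem.smooth} from initial times tending to $0$, and then (F1) at scale $\sqrt t$, we see that both flows are non-collapsed and satisfy
\begin{equation}\label{eq.At}
K\leq A/t,\qquad t\sup_{M_a}\big(|d\phi_a|^2+|\na^2\phi_a|\big)\to0\quad\text{as }t\to0 .
\end{equation}
In the same way, Lemma \ref{lem.local} gives $K\leq Cr^{-2}$ on $X\setminus Z$, and (F1) gives scale invariant bounds on all derivatives where $t\leq r^2$. At $t=0$ the two flows agree, and so do their first time derivatives. Hence
\begin{equation}\label{eq.tail}
|g_1-g_2|_{g_1}+|\phi_1-\phi_2|\leq Ct^2r^{-4}\qquad\text{where }t\leq r^2 .
\end{equation}

\smallskip
\textbf{The blow-up limits agree.} Take $t_i\to0$, and rescale both flows by $1/t_i$ near $p\in Z$. By \eqref{eq.At}, they subconverge to complete Ricci Flows $(\hat M_a,\hat g_a(t))_{t>0}$ with $K\geq0$ and constant maps. These constants agree by \eqref{eq.tail}. Both $\hat M_a$ contain $C_{\theta_p}\setminus\{o\}$, where $\hat g_a$ attains the cone metric locally smoothly as $t\to0$. So on this set $\hat g_a(t)$ is conformal to the cone metric and not larger than it, and it is asymptotic to it at infinity.

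The circle $\{r=\rho\}$ thus has length at most $2\pi\rho$, and it bounds a disc of area at most $C\rho^2$. By non-collapsing, this disc has diameter at most $C\rho$. Hence $\hat M_a$ is obtained from $C_{\theta_p}\setminus\{o\}$ by adding one point. By the removable singularity theorem, $\hat g_a=u_a|dz|^2$, where $z$ is the conformal coordinate of the cone and $u_a$ is a smooth positive solution of $\pt u_a=\Delta\log u_a$ on $\C\times(0,\infty)$.

Kato's inequality gives $\pt|u_1-u_2|\leq\Delta|\log(u_1/u_2)|$. With \eqref{eq.tail}, for $t\leq1$ and large $R$,
\[
\frac{d}{dt}\int_\C\xi(r/R)\,|u_1-u_2|\leq CR^{-4}.
\]
The integral tends to zero as $t\to0$, by the area bound near the vertex. Letting $R\to\infty$, we find $\hat g_1(1)=\hat g_2(1)$.

The embeddings of $\{r\leq3\}\subset\C$ into $M_1$ and $M_2$ which realise the convergence can be chosen to agree on $\{1\leq r\leq3\}$ with the common embedding into $X\setminus Z$. Composing one with the inverse of the other, for each $p$, and extending by the identity, we get diffeomorphisms $\Psi_i:M_2\to M_1$ with bounded derivatives at scale $\sqrt{t_i}$. Let $w_i$ be the pointwise norm of $(\Psi_i)_*(g_2,\phi_2)-(g_1,\phi_1)$ at time $t_i$. For every $R$, it tends to zero uniformly on the discs $D_{R\sqrt{t_i}}$. Together with \eqref{eq.tail}, this gives
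\begin{equation}\label{eq.init}
\sup w_i\to0,\qquad t_i^{-1}\int_{M_1}w_i\,d\mu\to0 .
\end{equation}

\smallskip
\textbf{The difference of the flows.} We compare the flows in the DeTurck gauge, as is done for Ricci Flow in \cite{BK}. Let $\Psi_{i,t}:(M_2,g_2(t))\to(M_1,g_1(t))$ be the harmonic map heat flow starting from $\Psi_i$ at time $t_i$. Write $(g,\phi)=(g_1,\phi_1)$ and
\[
(\Psi_{i,t})_*(g_2,\phi_2)=(\tilde g,\tilde\phi)=(g+h,\phi+\zeta),\qquad U=(h,\zeta),\qquad w=|U| .
\]
All geometric quantities refer to $(g,\phi)$. Let $\eps>0$ be small, to be fixed in terms of $A$. As long as $w\leq\eps$, the maps $\Psi_{i,t}$ are uniformly bi-Lipschitz, so they continue to exist as diffeomorphisms.

In dimension two, the curvature term in the Ricci--DeTurck equation \cite{Shi} is
\[
-2K\big((\tr_{\tilde g}g)\,\tilde g-g\big)=-2Kg-4K\mathring h+O(|K||h|^2),
\]
where $\mathring h$ is the trace-free part of $h$. Put $\mathcal L=\tilde g^{kl}\na_k\na_l$. In this gauge, $(\pt-\mathcal L)\tilde\phi$ consists only of the term involving the second fundamental form of $N$. With $q=|d\phi|+|d\tilde\phi|$, we obtain
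\begin{align*}
(\pt-\mathcal L)h&=-4K\mathring h+O\big(|K||h|^2+|\na h|^2+q|\na\zeta|\big),\\
(\pt-\mathcal L)\zeta&=O\big((|\na^2\phi|+q^2)w+q|\na\zeta|\big).
\end{align*}
The time derivative of $g$ contributes $4K|h|^2+O(e|h|^2)$ to $\pt|h|^2$, and $4K=2S+4\alpha e$. The term $-4K\mathring h$ contributes at most $4|h|^2$, as $K\geq-\frac12$. By \eqref{eq.At}, there is $\delta>0$, independent of $i$, with $1+q^2+|\na^2\phi|\leq\eps/t$ for $t\leq\delta$. So, while $w\leq\eps$ and $t\leq\delta$,
\[
(\pt-\mathcal L)w^2\leq-(2-C\sqrt\eps)|\na U|^2+\big(2S+C\sqrt\eps/t\big)w^2,\qquad C=C(A).
\]

\smallskip
\textbf{The $L^p$-estimate.} Choose $p\in(1,2)$ with $2A(p-1)\leq\frac12$, and put $v=w^p$. Since $|\na w|\leq|\na U|$,
\[
(\pt-\mathcal L)v\leq-p\big(p-1-C\sqrt\eps\big)w^{p-2}|\na U|^2+\big(pS+C\sqrt\eps/t\big)v .
\]
Writing $\mathcal Lv$ in divergence form produces an error of at most $C|\na h||\na v|\leq C\eps w^{p-2}|\na U|^2$. Also $(p-1)S\leq2(p-1)K\leq1/(2t)$. For a fixed small $\eps$ we conclude that
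\begin{equation}\label{eq.v}
\pt v\leq\na_k(\tilde g^{kl}\na_lv)+\big(S+t^{-1}\big)v
\end{equation}
in the weak sense. At zeros of $w$, this is justified by using $(w^2+\beta)^{p/2}$ and letting $\beta\to0$.

Since $\pt d\mu=-S\,d\mu$, it follows that $t^{-1}\int v\,d\mu$ is non-increasing. By \eqref{eq.init}, it is $o(1)$ as $i\to\infty$, uniformly in $t$. For $t\leq2t_i$, the maximum principle gives $\sup v\leq C\sup w_i^p=o(1)$. For $t\geq2t_i$, the geometry on $[t/2,t]$ is bounded at scale $\sqrt t$, so Moser's mean value inequality for \eqref{eq.v} gives
\[
\sup_{M_1}v(\cdot,t)\leq Ct^{-2}\int_{t/2}^t\int_{M_1}v\,d\mu\,dt'=o(1).
\]
For large $i$, the condition $w\leq\eps$ therefore persists up to time $\delta$, and $\sup_{M_1\times[t_i,\delta]}w\to0$.

\smallskip
\textbf{Conclusion.} For each $s\in(0,\delta]$, the maps $\Psi_{i,s}$ subconverge to an isometry $\Psi^s$ which identifies the two pairs at time $s$. By uniqueness for smooth initial data, it identifies the flows for all $t\geq s$. Parabolic estimates at scale $\sqrt t$ give $|\pt\Psi_{i,t}|\leq Ct^{-1/2}$. Hence $\Psi^s$ moves a given point of $X\setminus Z$ by at most $C\sqrt s$ when $s$ is small. All $\Psi^s$ are isometries at time $\delta$, so they subconverge as $s\to0$, and the limit is the required $\Psi$.
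\end{proof}

\section{Long-time behaviour and proofs of the main results}\label{sec.long}
\begin{proof}[Proof of Theorem \ref{thm.global}]
After normalising the area, (i) is Proposition \ref{prop.T}, and (ii) follows from Propositions \ref{prop.ex} and \ref{prop.uniq}. By \eqref{eq.angle}, each cone point lowers the energy by at least $E_*$. So after finitely many restarts the solution is smooth for all remaining time.
\end{proof}

From now on, $(g,\phi)$ is the solution of \eqref{eq.N} after its last singular time. We have $\iint\D<\infty$, $\bar S\nearrow\sigma$, and
\[
(\pt-\Delta)S=S(S-\bar S)+2\alpha\D .
\]
The minimum $S_{\min}\leq\bar S$ thus satisfies $S_{\min}'\geq S_{\min}(S_{\min}-\bar S)$, and it is non-decreasing while it is non-positive. Hence $S\geq-C$ and $\int|K|d\mu\leq C$ for all time. If $\sigma\leq0$, the same inequality forces $S_{\min}\to\sigma$. Since the mean of $S$ also tends to $\sigma$,
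\begin{equation}\label{eq.L1}
\int_M|S-\sigma|\,d\mu\to0\qquad\text{if }\sigma\leq0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm.map}]
As $\iint\D<\infty$, there are times $t_i'=t_i+o(1)$ at which $\int\D\,d\mu\to0$. Apply Proposition \ref{prop.min}(i) at these times.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.metric}]
Suppose that $|B_{t_i}(x_i,1)|$ does not tend to zero. Proposition \ref{prop.comp} then applies, along a subsequence, to the unnormalised flows which equal $(g(t_i),\phi(t_i))$ at time $0$. We call the resulting conical pair a \emph{thick limit}. Near regular points the convergence is smooth on a time interval, so every thick limit has $\D=0$. If $\sigma\leq0$, it is stationary by \eqref{eq.L1}.

\smallskip
\textbf{Case $\sigma<0$.} A thick limit $X$ has finite area and integrable curvature. By Huber's theorem \cite{Hub}, $X\setminus Z$ is conformally a closed Riemann surface with finitely many punctures, and $\phi$ extends smoothly over these by \cite{SU}. At an end, write $g=\ee^{2u}|dz|^2$ on a punctured disc. The function $\ee^{2u}e$ is smooth across $0$, so there is a smooth $u_0$ with $-\Delta u_0=\alpha\,\ee^{2u}e$. Then $u_1=u-u_0$ solves $\Delta u_1=\frac12|\sigma|\ee^{2u_0}\ee^{2u_1}$. By \cite{KR}, an isolated singularity of this equation is either conical or of the form
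\[
u_1=-\log|z|-\log\log(1/|z|)+\text{(a continuous function)} .
\]
Completeness selects the second form. So the end is a cusp, along which $e\to0$ and $K\to\sigma/2$. The total geodesic curvature of the circles $|z|=\rho$ has a limit, as $K$ is integrable, and the expansion shows that this limit is $0$. Gauss--Bonnet and \eqref{eq.angle} now give
\[
2\pi\chi(X)=\alpha\Big(E(g,\phi)+\sum_{p\in Z}m_p\Big)-\tfrac12|\sigma|\,|X| .
\]
If $\chi(X)<0$, then $|X|\geq4\pi/|\sigma|$. If $X$ is non-compact and $\chi(X)\geq0$, then it has genus zero and the bracket is positive, hence at least $E_*$. Thick limits based at mutually diverging points use disjoint portions of area and energy, and they are non-compact if there is more than one. Their number is therefore bounded. We pass to a subsequence with a maximal such family $X_1,\dots,X_k$.

Next we show that no area is lost. Proposition \ref{prop.min}(ii) holds at the times $t_i'$. Consider one of its balls whose area does not tend to zero. By Propositions \ref{prop.comp} and \ref{prop.reg}, it is covered up to arbitrarily small area by boundedly many balls on which $|K|+e$ stays bounded between $t_i'$ and $t_i$. So the covering property also holds at the times $t_i$. By maximality, each ball of such a cover either has area tending to zero or stays at bounded distance from one of the base points. Hence $\sum|X_j|=1$.

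Finally, cut $M$ along the circles corresponding to $|z|=\rho_i$ in all cusps, where $\rho_i\to0$ slowly. Let $\Omega_i$ be a component which does not correspond to any $X_j$. Its area and the total geodesic curvature of its boundary tend to zero. By Gauss--Bonnet and \eqref{eq.L1}, $\alpha E(\Omega_i)-2\pi\chi(\Omega_i)\to0$. So for large $i$ it is an annulus or a disc, with the stated energy.

\smallskip
\textbf{Case $\sigma=0$.} Here $K\geq-o(1)$. If a thick limit exists, it has non-negative curvature and finite area, and is therefore compact by Bishop--Gromov. Otherwise the second alternative holds.

\smallskip
\textbf{Case $\sigma>0$.} The corresponding unnormalised flow has $V'\to-\sigma$. It becomes extinct at a finite time $T$, and $V/(T-t)\to\sigma$. Along it, $W(\cdot,\cdot,\lambda)$ is bounded below for $\lambda\leq\sup V$, by monotonicity and Lemma \ref{lem.nc}(i). By scale invariance and Lemma \ref{lem.nc}(ii), the normalised metrics have bounded diameter. So there is a compact thick limit $X$.

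The function $W(\cdot,\cdot,T-t)$ is non-decreasing, and testing with constants shows that it is bounded above. Hence it converges. Rescale the unnormalised flow so that it equals $(g(t_i),\phi(t_i))$ at time $0$. Its extinction time is then $T_i\to1/\sigma$. Let $u_i^2$ solve the conjugate heat equation on $[-1,T_i/2]$, starting from a minimiser of $\W$ at time $T_i/2$. Along this solution, $\W$ lies between the values of $W$ at the two endpoints. So it is bounded, and the time integral of \eqref{eq.W} tends to zero.

By Proposition \ref{prop.reg} and local parabolic estimates, $u_i^2$ subconverges smoothly on a two-sided neighbourhood of $(X\setminus Z)\times\{0\}$. By Lemma \ref{lem.nc}(i) and the Sobolev inequality, $u_i(0)$ is bounded in $L^4$, so no mass is lost at $Z$. The strong maximum principle shows that the limit is positive on the connected set $(X\setminus Z)\times\{0\}$. As $\D=0$, we obtain from \eqref{eq.W} a function $f$ on $X\setminus Z$ with
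\[
\na^2f=\tfrac12(\sigma-S)g,\qquad d\phi(\na f)=0 .
\]
If $\phi$ is constant, this is the equation of a gradient shrinking Ricci soliton. Otherwise $\phi$ is an immersion on a dense set, so $f$ is constant and $S=\sigma$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.bounded}]
A cone point has $E_*\leq m_p<2\pi/\alpha$, so none occurs at finite or infinite time. By (F1) it suffices to bound $K$ from above. If $\sigma>0$, every sequence of time slices subconverges smoothly, which gives the bound. The limits are stationary, because a smooth Ricci soliton on $S^2$ is round \cite{Ha}.

Let $\sigma\leq0$, and suppose that $K(x_i,t_i)=\max_{M\times[0,t_i]}K\to\infty$. Rescale so that $K(x_i,t_i)=1$. Then $-o(1)\leq K\leq1$, all derivatives are bounded, and the total area tends to infinity.

We claim that the injectivity radius at $x_i$ is bounded below. Otherwise there are simple geodesic loops at $x_i$ whose length tends to zero, and $|B(x_i,R)|\to0$ for every $R$. If the loop separates, each side has $|\int K|\geq\pi$ by Gauss--Bonnet. Each side then has area at least $\pi$, and so it leaves $B(x_i,R)$. If the loop does not separate, its lift divides the dual infinite cyclic cover into two unbounded parts. In either case, there is a minimising geodesic which meets the loop, or its lift, and extends for a length $R/2$ in both directions. Along it, the second variation formula gives $\int K\eta^2\leq\int\eta'^2\leq C/R$ for a cut-off function $\eta$ at scale $R$. For large $R$ and $i$ this is impossible, since $K\geq\frac12$ on a ball of definite size about $x_i$.

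We thus obtain a complete non-compact limit with $K\geq0$ and $K\not\equiv0$. By the theorems of Cohn-Vossen and Huber, it is conformal to $\C$ and $\int K\leq2\pi$. It has $\D=0$, and $S=0$ by \eqref{eq.L1}. So its map extends to a non-constant harmonic sphere with $\alpha E=\int K\leq2\pi$, a contradiction.

Finally, $e$ is now bounded and the regions $\Omega_i$ have area tending to zero. Their energy therefore tends to zero, and they cannot be discs.
\end{proof}

\begin{remark}\label{rem.example}
We close by showing that singular times occur, with an argument in the spirit of Qing \cite{Q}. Let $N_L$ be the connected sum of two copies of $\C P^2$ along a neck $S^3\times[0,L]$. By crossing the neck along a very long cylinder, we find pairs on $S^2$ in the homology class $(1,1)$ whose energy is at most a constant $\Lambda$ independent of $L$. For large $L$, the monotonicity formula shows that no connected union of branched minimal spheres of total area at most $\Lambda$ represents this class.

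Let $\alpha\Lambda<4\pi$, and suppose that the solution starting from such a pair stays smooth. Then $\sigma>0$, so the diameters are bounded and a uniform isoperimetric inequality holds. On a cylinder $\Cyl$ from the proof of Proposition \ref{prop.min}, the area $a(s)$ to the left of the circle $\{s\}\times S^1$ therefore satisfies $a'\geq c\min(a,1-a)$. Hence $|\U_s|\leq C\ee^{-c|s-s_0|}$ for some $s_0$. Split $\Cyl$ at $s_0$, and let $E_k$ be the energy of one part, shortened by $k$ at each finite end. Then \eqref{eq.neck} gives $E_{k+2}\leq C(E_k-E_{k+2})+C\ee^{-ck/2}$, so $E_k$ decays exponentially. Summing the oscillations in \eqref{eq.osc}, and using that the necks carry no energy in the limit, we get $\lim_{R\to\infty}\limsup_i\diam\phi_i(\Cyl_R)=0$. Thus $\psi(\Sigma)$ is connected and represents the class $(1,1)$, a contradiction.
\end{remark}

\end{document}
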